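\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Hn}{\mathcal{H}^{N-1}}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\na}{\nabla}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

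\title[Optimal stability without uniform regularity]{Optimal stability for the anisotropic soap bubble theorem without uniform regularity and in the presence of bubbling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove linear stability estimates for the anisotropic Alexandrov theorem, in every dimension, with constants independent of the regularity of the boundary. First, the $L^2$ estimate of Gon\c{c}alves da Silva and Poggesi holds for all sets below the two-bubble isoperimetric threshold, and for all sets without thin necks. Second, when bubbling is allowed, the $L^1$ distance to a family of equal Wulff balls is bounded linearly by a one-sided $L^1$ deviation of the mean curvature. This rate is optimal, requires only a bound on the isoperimetric ratio, and is new also in the isotropic case. Third, the sharp quantitative Alexandrov inequality of Julin, Morini, Oronzio and Spadaro extends from $\RR^3$ to $\RR^N$. The proofs rest on a Reilly-type identity for a torsion problem with bounded flux.
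\end{abstract}
\maketitle

\section{Introduction}

This paper gives optimal quantitative versions of the anisotropic soap bubble theorem. Their constants involve neither the regularity of the boundary nor a pointwise bound on its curvature. Both closeness to one Wulff ball and closeness to several are treated.

\subsection{The classical case: background and state of the art}
By Alexandrov's theorem, balls are the only smooth bounded domains in $\RR^N$, $N\ge2$, whose boundary has constant mean curvature. A domain with almost constant mean curvature may instead be close to a union of several equal balls. This is called \emph{bubbling}.

Bubbling was quantified by Ciraolo and Maggi \cite{CM} for uniform deviations of the mean curvature, and by Julin and Niinikoski \cite{JN} for $L^{N-1}$ deviations. Poggesi \cite{Po} treated the one-sided $L^1$ deviation used below. He bounds the errors in volume and perimeter by the deviation raised to the power $2/((2N+7)\max\{4,N\})$, with a constant depending on the diameter and on a pointwise lower bound for the mean curvature. The optimal rate is described as open in \cite{Po} and in \cite{GP}.

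Sharp rates are known under hypotheses that exclude bubbling. We mention \cite{KM} for nearly spherical sets and \cite{CV} for uniformly regular ones, and refer to \cite{GP} for a survey. In $\RR^3$, Julin, Morini, Oronzio and Spadaro \cite{JMOS} proved a sharp inequality assuming only that the perimeter stays below that of two equal balls of the same total volume; see also \cite{BZ}. In arbitrary dimension, Figalli and Zhang \cite{FZ} obtained a sharp $L^2$ estimate for sets already known to have small excess. To deduce this smallness from a perimeter bound, one so far needed uniform mean convexity or a small $L^{N-1}$ deviation \cite[Remark 1.4]{FZ}.

\subsection{The anisotropic case}
The rigidity theorem is due to He, Li, Ma and Ge \cite{HLMG}. Qualitative bubbling theorems were proved in \cite{DMMN}, for $L^2$ deviations and uniformly mean convex sets, and in \cite{Sa}, for $L^{N-1}$ deviations. Both papers also treat degenerating ellipticity, which we do not. A quantitative theorem in the plane is in \cite{KK}. Our starting point is \cite[Theorem 1.1]{GP}, a linear estimate of closeness to one Wulff ball whose constant depends on the $C^{1,1}$ regularity of the boundary.

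\subsubsection{Main results}
We work in the setting of \cite{GP}. The Finsler norm $H\in C^{2,\alpha}(\RR^N\setminus\{0\})$, $0<\alpha<1$, is convex, positively $1$-homogeneous and positive away from the origin. It need not be even. We assume that $V:=H^2/2$ satisfies
\begin{equation}\label{ell}
\lambda I\le \na^2V\le\Lambda I\quad\text{in }\RR^N\setminus\{0\},\qquad 0<\lambda\le\Lambda .
\end{equation}
The dual norm is $H_0(x)=\max_{\xi\ne0}\ip x\xi/H(\xi)$. Wulff balls are denoted by $B_r(z)=\{H_0(x-z)<r\}$, with $B_r=B_r(0)$, and Euclidean balls by $\BB_r(z)$.

Let $\Om$ be a nonempty bounded open set, not necessarily connected, with boundary $\Ga$ of class $C^{1,1}$ and outer unit normal $\nu$. We write
\[
\nu_H=\na H(\nu),\qquad \cM^H=\frac{\dv_\Ga\nu_H}{N-1},\qquad P_H(\Om)=\int_\Ga H(\nu)\,d\Hn,\qquad \nu_z(x)=\frac{\na H_0(x-z)}{|\na H_0(x-z)|}.
\]
The reference curvature and the isoperimetric ratio are
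\[
\cM^H_0=\frac{P_H(\Om)}{N|\Om|},\qquad \cI(\Om)=\frac{P_H(\Om)^N}{N^N|B_1||\Om|^{N-1}}.
\]
The ratio is scale invariant, is at least $1$ by the Wulff inequality, and equals $m$ for $m$ disjoint equal Wulff balls. After a dilation we may assume that
\begin{equation}\label{norm}
\cM_0^H=1,\qquad\text{so that}\qquad P_H(\Om)=N|\Om|\quad\text{and}\quad |\Om|=\cI(\Om)|B_1|.
\end{equation}

Our first theorem removes uniform regularity from the estimate of \cite{GP}.

\begin{thm}[Optimal stability without uniform regularity]\label{T1}
Let $H$ and $\Om$ be as above, assume \eqref{norm}, and let $\vartheta>0$. Suppose that at least one of the following holds:
\begin{enumerate}[\rm(a)]
\item $\cI(\Om)\le2-\vartheta$;
\item every set of finite perimeter $E\subset\Om$ with $\min\{|E|,|\Om\setminus E|\}\ge\frac12|B_1|$ has $\Hn(\Om\cap\partial^*E)\ge\vartheta$.
\end{enumerate}
Then there is $z\in\RR^N$ such that
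\begin{equation}\label{eT1}
\|1-H_0(x-z)\|_{L^2(\Ga)}+\|\nu_H-(x-z)\|_{L^2(\Ga)}+\|\nu-\nu_z\|_{L^2(\Ga)}\le C\,\|\cM^H-1\|_{L^2(\Ga)},
\end{equation}
where $C$ depends only on $N,\lambda,\Lambda,\vartheta$ and an upper bound for the diameter of $\Om$.
\end{thm}

\begin{rem}
(i) Theorem \ref{T1} contains \cite[Theorem 1.1]{GP}. Indeed, consider connected sets with given diameter and given $C^{1,1}$, or merely Lipschitz, regularity. For these $\cM_0^H$ is bounded above and away from zero, and (b) follows from the relative isoperimetric inequality. As observed in \cite{GP}, ellipsoids show that the linear rate is optimal.

(ii) Two disjoint unit Wulff balls show that the threshold $2$ in (a) is optimal. A Wulff ball with a tiny distant companion shows that the first two terms in \eqref{eT1} require a diameter bound.
\end{rem}

Our second theorem allows bubbling.

\begin{thm}[Optimal stability with bubbling]\label{T2}
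Let $H$ and $\Om$ be as above, and assume \eqref{norm} and $\cI(\Om)\le M$. Then there are $m\ge1$ and $z_1,\dots,z_m\in\RR^N$ such that
\begin{multline}\label{eT2}
\Big\|\chi_\Om-\sum_{i=1}^m\chi_{B_1(z_i)}\Big\|_{L^1(\RR^N)}+\big|P_H(\Om)-mP_H(B_1)\big|\\
+\int_\Ga\min\Big\{1,\min_i|\nu_H-(x-z_i)|^2\Big\}\,d\Hn\le C\int_\Ga(1-\cM^H)^+\,d\Hn,
\end{multline}
where $C$ depends only on $N$, $H$ and $M$.
\end{thm}

\begin{rem}
Let $\ve$ denote the integral on the right of \eqref{eT2}.

(i) The rate is optimal for each of the three terms and for every $H$. Take $\Om=B_s\cup B_r(y)$ with $y$ far away, $r\to0$ and $s^{N-1}+r^{N-1}=s^N+r^N$. Then $s-1$, $\cI(\Om)-1$ and $\ve$ are all comparable to $r^{N-1}$. The first two terms are small only if $m=1$, and in that case each of the three terms is at least $r^{N-1}/C$.

(ii) By \eqref{eT2}, the set $\Om\,\triangle\bigcup_iB_1(z_i)$ and the overlaps $B_1(z_i)\cap B_1(z_j)$, $i\ne j$, have measure at most $C\ve$. For small $\ve$, the balls therefore become disjoint when their radii are reduced by $C\ve^{1/N}$. We do not claim a linear rate for exactly disjoint balls. By \eqref{point} below, the excess $\int_\Ga\min_i|\nu-\nu_{z_i}|^2$ is also at most $C\ve$.

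(iii) No bound on the diameter or on $\min\cM^H$ is assumed. To our knowledge, even the resulting compactness statement is new in the isotropic case, for $L^1$ deviations if $N\ge3$ and for $L^2$ deviations if $N\ge4$. Hausdorff closeness of the boundaries fails in this generality, as a ball with a tiny hole shows.
\end{rem}

The last theorem removes the diameter from the excess estimate and allows any reference constant. It uses the Michael--Simon inequality in the following form: for every smooth bounded open set with boundary $\Ga$ and every Lipschitz $g\ge0$ on $\RR^N$,
\begin{equation}\label{MS}
\int_\Ga g\,d\Hn\le C_S\,\Hn(\Ga\cap\{g>0\})^{\frac1{N-1}}\int_\Ga\big(|\na g|+|\cM^H|g\big)\,d\Hn .
\end{equation}
For the Euclidean norm this follows from \cite{MS} and H\"older's inequality, and it is elementary if $N=2$. A Michael--Simon inequality for even convex $H$ is the subject of the recent preprint \cite{FT}; see also \cite{DGPR}. Theorems \ref{T1} and \ref{T2} do not use \eqref{MS}.

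\begin{thm}[Sharp quantitative Alexandrov inequality]\label{T3}
Let $H$ be the Euclidean norm or, more generally, a Finsler norm as above satisfying \eqref{MS}. Assume \eqref{norm} and $\cI(\Om)\le2-\vartheta$ with $\vartheta>0$. Then for every $c\in\RR$ there is $z\in\RR^N$ such that
\begin{equation}\label{eT3}
\cI(\Om)-1+|\Om\triangle B_1(z)|^2+\|\nu-\nu_z\|^2_{L^2(\Ga)}+|c-1|^2\le C\,\|\cM^H-c\|_{L^2(\Ga)}^2,
\end{equation}
where $C$ depends only on $N,\lambda,\Lambda,\vartheta$ and $C_S$.
\end{thm}

In the Euclidean case, the bound on $\cI(\Om)-1$ is the inequality of \cite{JMOS}, now in every dimension. The remaining terms give the estimate of \cite{FZ}, with the optimal isoperimetric threshold in place of small excess. The qualitative regularity assumed in \cite{FZ} is slightly lower than ours.

The main new idea is to change the torsion problem. In the identities of \cite{MP,Po,GP}, the curvature deviation is multiplied by the square of the boundary flux of the torsion function, and bounding that flux requires pointwise information on $\Ga$. We use instead an energy with almost linear growth. A Reilly-type identity still holds, and the flux is bounded in terms of $\cI(\Om)$ alone.

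\subsection{Organisation of the paper}
Section \ref{S2} introduces the modified torsion problem. Section \ref{S3} contains the fundamental identity and its consequences, and Section \ref{S4} locates the bubbles. Theorems \ref{T1}, \ref{T2} and \ref{T3} are proved in Sections \ref{S5}, \ref{S6} and \ref{S7}.

\section{Setting and background results}\label{S2}

From now on \eqref{norm} holds and $\cI(\Om)\le M$. In Sections \ref{S2}--\ref{S4}, $C$ denotes constants depending only on $N,\lambda,\Lambda,M$. In particular $|\Om|+\Hn(\Ga)\le C$. We put $d\sigma=H(\nu)\,d\Hn$. Integrals with no measure displayed are taken with respect to $dx$ or $d\Hn$.

\subsection{On Finsler norms and the anisotropic mean curvature}
Let $V_0=H_0^2/2$. We use the following standard facts; see \cite[Section 2.1]{GP}. The maps $\na V$ and $\na V_0$ are mutually inverse, $V_0\in C^{2,\alpha}(\RR^N\setminus\{0\})$, and $\Lambda^{-1}I\le\na^2V_0\le\lambda^{-1}I$. Moreover,
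\[
H(\na H_0)=H_0(\na H)=1,\qquad \ip{\na H(\xi)}{\xi}=H(\xi),\qquad\na^2H(\xi)\xi=0,\qquad \frac{|x|}{\sqrt\Lambda}\le H_0(x)\le\frac{|x|}{\sqrt\lambda}.
\]
Since $H_0(\nu_H)=1$ and $\na V_0(\nu_H)=\nu/H(\nu)$, the Lipschitz continuity of $H_0$ and $\na V_0$ gives
\begin{equation}\label{point}
|1-H_0(x-z)|+|\nu-\nu_z|\le C|\nu_H-(x-z)|\qquad\text{on }\Ga\setminus\{z\}.
\end{equation}
We fix $\kappa:=\sqrt\lambda/100$, so that $|x|\le\kappa$ implies $H_0(x)\le1/100$.

The first variation formula for $P_H$ states that, for $Z\in C^1(\RR^N;\RR^N)$,
\begin{equation}\label{var}
(N-1)\int_\Ga\cM^H\ip Z\nu=\int_\Ga\big(H(\nu)\dv Z-\ip{\nu}{\na Z\,\nu_H}\big).
\end{equation}

It suffices to prove the three theorems for smooth $\Ga$. Indeed, mollifying a $C^{1,1}$ defining function gives smooth sets whose boundaries converge to $\Ga$, as local graphs, in $C^1$ and in $W^{2,2}$. They are images of $\Om$ under diffeomorphisms tending to the identity in $C^1$. After normalisation they satisfy the hypotheses with slightly worse constants. In (b), the factor $\frac12$ is replaced by $\frac34$, which is all we shall use. The proofs give a bounded number of centres at bounded distance from the set, so the estimates pass to the limit along a subsequence. Henceforth $\Ga$ is smooth.

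\subsection{On a torsion problem with bounded flux}
Let $K=3M^{1/N}\ge3$ and $\delta\in(0,1)$. Choose a smooth function $a$ on $[0,\infty)$ with
\[
a(t)=t\ \text{ for }t\le K,\qquad\delta\le a'\le1,\qquad a(t)\le K+1+\delta t,
\]
and let $\Phi(\xi)=\int_0^{H(\xi)}a(t)\,dt$. Then $\Phi=V$ on $\{H\le K\}$, and
\begin{equation}\label{Phi}
\na^2\Phi=a'(H)\,\na H\otimes\na H+a(H)\,\na^2H,\qquad \delta\lambda I\le\na^2\Phi\le\Lambda I .
\end{equation}
Let $u\in W^{1,2}_0(\Om)$ be the weak solution of $\dv(\na\Phi(\na u))=N$. We set
\[
\tau=H(\na u),\qquad\rho=a(\tau),\qquad\nn=\na H(\na u),\qquad X=\na\Phi(\na u)=\rho\,\nn,\qquad Y=x-X .
\]
Thus $\rho=H_0(X)$, $\dv X=N$ and $\dv Y=0$ in $\Om$. Where $\rho\le3$ we have $\rho=\tau$ and $\na u=\na V_0(X)$. If $\Om=B_1(z)$, then $Y\equiv z$. Outside $\overline\Om$ we put $u=0$, $X=0$ and $Y=x$.

For fixed $\delta$ the equation is uniformly elliptic, so $u$ has the same qualitative regularity as the usual torsion function. Namely, $u\le0$, $u\in C^{1,\gamma}(\overline\Om)$ for some $\gamma>0$ by \cite[Theorem 1]{Li}, and $u\in W^{2,2}_{\rm loc}(\Om)$ by difference quotients. Comparison with $V_0(x-y)-r^2/2$ on small interior Wulff balls $B_r(y)$ shows that $\na u$ is a positive multiple of $\nu$ on $\Ga$. By Schauder theory, $u$ is then $C^2$ near $\Ga$, up to the boundary. Hence
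\[
\na u,\ X\in W^{1,2}(\Om)\cap C(\overline\Om),\qquad X=\rho\,\nu_H\quad\text{on }\Ga .
\]
The set $\Om\cap\{\na u=0\}$ is negligible, because $\na X=0$ almost everywhere on it while $\dv X=N$.

\begin{lem}\label{bounds}
If $\delta$ is small enough, depending on $\Om$, then $-K^2\le u\le0$ and $\rho\le K+3$ in $\overline\Om$.
\end{lem}

\begin{proof}
For $k\ge0$ let $\omega(k)=|\{u<-k\}|$, $J(k)=\int(-u-k)^+$ and $r(k)=(\omega(k)/|B_1|)^{1/N}\le K/3$. Test the equation with $(-u-k)^+$ and use $ta(t)\ge Kt-K^2/4$, the coarea formula and the Wulff inequality. As long as $\omega(k)>0$, this gives
\[
NJ(k)=\int_{\{u<-k\}}\tau a(\tau)\ge K\int_k^\infty P_H(\{u<-t\})\,dt-\frac{K^2}4\omega(k)\ge\frac{NK}{r(k)}J(k)-\frac{K^2}4\omega(k).
\]
Therefore $J\le c_0\,\omega^{1+1/N}$ with $c_0=\frac{3K}{8N}|B_1|^{-1/N}$. Since $J'=-\omega$, integrating $(J^{1/(N+1)})'$ yields $\max(-u)\le(N+1)c_0|\Om|^{1/N}\le K^2$, for every $\delta$.

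Next choose $r>0$ such that each $x_0\in\Ga$ is touched from outside $\Om$ by a set $\{d<r\}$, where $d(x)=H_0(y-x)$ and $y=y(x_0)$. Define $\ell$ by $1/\ell=N+(N-1)(K+3)/r$. Define $\psi$ on $[r,r+\ell]$ by
\[
\psi(r)=0,\qquad a(\psi'(t))=K+3-(t-r)/\ell .
\]
The function $\underline u=-\psi(d)$ satisfies $\na\Phi(\na\underline u)=a(\psi'(d))(y-x)/d$, and so
\[
\dv\na\Phi(\na\underline u)=\frac1\ell-\frac{N-1}d\,a(\psi'(d))\ge N\qquad\text{in }\{r<d<r+\ell\}.
\]
Since $a(\psi')\ge K+2$, we have $\psi'\ge1/\delta$. If $\delta\le\ell/K^2$, it follows that $\underline u\le u$ on the boundary of $\Om\cap\{d<r+\ell\}$, and hence inside. Both functions vanish at $x_0$, so $\tau(x_0)\le\psi'(r)$. Thus $\rho\le K+3$ on $\Ga$.

Finally, each directional derivative $\partial_\theta u$ solves $\dv(\na^2\Phi(\na u)\na\partial_\theta u)=0$ and attains its maximum on $\Ga$. The same is therefore true of $\tau=\max_{\theta\in\partial B_1}\partial_\theta u$.
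\end{proof}

We fix such a $\delta$. The regularity of $\Ga$ enters only through this choice, and no constant below depends on $\delta$.

\section{A fundamental identity and its consequences}\label{S3}

In $\Om$ we define
\[
Q=\tr\big((\na Y)^2\big),\qquad P=\int_0^\tau ta'(t)\,dt-u-\frac12,\qquad A=\na^2\Phi(\na u),\qquad\widetilde A=\frac{\rho}{\tau a'(\tau)}A .
\]
Here $P$ is a version of Weinberger's $P$-function \cite{We}. Where $\rho\le3$ it equals $V_0(X)-u-\frac12$, so $|P|\le C$ there. On $\Ga$ it has the sign of $\rho-1$.

\begin{lem}\label{alg}
Almost everywhere in $\Om$ we have $Q\ge0$ and
\[
\na Y\,X=-\widetilde A\na P,\qquad\widetilde A\na u=X,\qquad\ip X{\na\rho}=\rho(1+e)\quad\text{with }|e|\le\sqrt Q .
\]
Moreover, $|\na Y|^2\le(\Lambda/\lambda)Q$ almost everywhere in $\Om\cap\{\rho\le3\}$.
\end{lem}

\begin{proof}
Write $\na Y=AT$ with the symmetric matrix $T=A^{-1}-\na^2u$. Then $Q=|A^{1/2}TA^{1/2}|^2$. Where $\rho\le3$ we have $A=\na^2V(\na u)$, and the last claim follows from \eqref{ell}.

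By \eqref{Phi}, $A\na u=a'\tau\,\nn$, which gives $\widetilde A\na u=X$. Since $\na^2u\,\nn=\na\tau$, it also gives
\[
T\nn=\frac{\na u}{a'\tau}-\na\tau=-\frac{\na P}{a'\tau}.
\]
This proves the first identity. It proves the third with $e=-a'\ip{\nn}{T\nn}$. Finally, $\sqrt{a'}A^{-1/2}\nn$ is a unit vector, so $|e|\le|A^{1/2}TA^{1/2}|$.
\end{proof}

For $g=1$ and $a(t)=t$, the next statement is Reilly's identity \cite{Re} as used in \cite{MP,DMMN,GP}. Identities of this kind for quasilinear operators appear, for example, in \cite{CiM}.

\begin{thm}[A weighted fundamental identity]\label{identity}
For every $g\in W^{1,2}(\Om)\cap C(\overline\Om)$,
\begin{equation}\label{R}
\int_\Om\Big(gQ+\ip{\widetilde A\na P}{\na g}\Big)=(N-1)\int_\Ga g\,\rho\,(1-\rho\cM^H)\,d\sigma .
\end{equation}
In particular, with $\ve:=\int_\Ga(1-\cM^H)^+$,
\begin{equation}\label{D}
D:=\frac1{N-1}\int_\Om Q+\int_\Ga(\rho-1)^2\,d\sigma=\int_\Ga\rho^2(1-\cM^H)\,d\sigma\le C\ve .
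\end{equation}
\end{thm}

\begin{proof}
Each $\partial_jY$ is a divergence-free $L^2$ field, continuous near $\Ga$. We test it with $gX_j$ and sum over $j$. Since $\tr(\na Y\na X)=-Q$, we obtain
\[
\int_\Om\big(\ip{\na g}{\na Y\,X}-gQ\big)=\int_\Ga g\,\ip\nu{\na Y\,X}.
\]
On $\Ga$ we have $\nu^T\na\nn=0$. Hence $\dv\nn=(N-1)\cM^H$, and the equation reads $\ip\nn{\na\rho}=N-(N-1)\rho\cM^H$. Therefore
\[
\ip\nu{\na Y\,X}=\rho H(\nu)\big(1-\ip\nn{\na\rho}\big)=-(N-1)\rho(1-\rho\cM^H)H(\nu),
\]
and \eqref{R} follows from Lemma \ref{alg}. The divergence theorem and \eqref{norm} give
\begin{equation}\label{mean}
\int_\Ga(\rho-1)\,d\sigma=N|\Om|-P_H(\Om)=0 .
\end{equation}
Now \eqref{D} follows from \eqref{R} with $g=1$, from \eqref{mean} and from Lemma \ref{bounds}.
\end{proof}

The region where the equation has been modified is small.

\begin{lem}\label{small}
We have $\int_{\{\rho>2\}}(1+\tau)\le CD$.
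\end{lem}

\begin{proof}
The field $Z=(\rho-2)^+X$ has $\dv Z=N(\rho-2)^++\rho(1+e)\chi_{\{\rho>2\}}$, and its flux through $\Ga$ is at most $CD$. Since $1+e\ge\frac12-\frac12Q$ and $\rho\le C$, we get $|\{\rho>2\}|\le CD$. Integrating $\dv(uZ)$ then gives
\[
\int_\Om(\rho-2)^+\rho\,\tau=-\int_\Om u\dv Z\le C\int_{\{\rho>2\}}(1+\sqrt Q)\le CD .
\]
This controls $\tau$ where $\rho>3$. Elsewhere $\tau\le3$.
\end{proof}

The next lemma replaces the trace and Poincar\'e inequalities of $\Om$. It carries information from the set where $X$ is small to the whole of $\overline\Om$.

\begin{lem}\label{hardy}
If $g\in W^{1,2}(\Om)\cap C(\overline\Om)$ is nonnegative, then
\[
\int_\Ga g+\int_\Om g\le CD\max g+C\int_{\Om\cap\{|X|\le\kappa\}}g+C\int_{\Om\cap\{\rho<3\}}\Big[\big(\ip X{\na g}-g\big)^++g\sqrt Q\Big].
\]
\end{lem}

\begin{proof}
Let $\rho_0=\kappa/\sqrt\Lambda$, so that $\rho\le\rho_0$ implies $|X|\le\kappa$. Let $\phi(t)=(3-t)^+\max\{t,\rho_0\}^{-N-1}$. By Lemma \ref{alg},
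\[
\dv\big(g\phi(\rho)X\big)=\phi(\rho)\big(\ip X{\na g}-g\big)+g\big[(N+1)\phi(\rho)+\rho\phi'(\rho)\big]+g\rho\phi'(\rho)e .
\]
The square bracket is bounded, and equals $-\rho^{-N}$ for $\rho_0<\rho<3$. The flux through $\Ga$ is $\int_\Ga g\phi(\rho)\rho\,d\sigma$. Integration thus bounds the integrals of $g$ over $\Om\cap\{\rho<3\}$ and over $\Ga\cap\{\frac12\le\rho\le2\}$. The remaining parts of $\Om$ and $\Ga$ have measure at most $CD$, by Lemma \ref{small} and \eqref{D}.
\end{proof}

By H\"older's inequality, \eqref{D} bounds $\|\rho-1\|_{L^1(\Ga)}$ only by $C\sqrt\ve$. The weight in \eqref{R} improves this to $C\ve$, which is the source of the linear rate in Theorem \ref{T2}.

\begin{prop}\label{linP}
We have $\int_\Ga|\rho-1|+\int_{\Om\cap\{\rho\le3\}}|P|\le C\ve$.
\end{prop}

\begin{proof}
Let $\Theta:\RR\to[0,1]$ be Lipschitz and nondecreasing. Taking $g=\Theta(P)$ in \eqref{R}, we find
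\begin{equation}\label{Th}
\int_\Om\Theta'(P)\ip{\widetilde A\na P}{\na P}+(N-1)\int_\Ga\Theta(P)\rho(\rho-1)\,d\sigma\le(N-1)\int_\Ga\rho^2(1-\cM^H)^+d\sigma\le C\ve .
\end{equation}
Letting $\Theta$ increase to $\chi_{(0,\infty)}$ gives $\int_\Ga(\rho-1)^+d\sigma\le C\ve$. By \eqref{mean}, $\int_\Ga|\rho-1|\le C\ve$. Returning to \eqref{Th}, we obtain
\begin{equation}\label{lev}
\int_\Om\psi(P)\ip{\widetilde A\na P}{\na P}\le C\ve\,\|\psi\|_{L^1(\RR)}\qquad\text{for all }0\le\psi\in C_c(\RR).
\end{equation}

Let $\gamma$ be a mollification of $t\mapsto\min\{|t|,1\}$, so that $|\gamma'|\le1$ and $\|\gamma''\|_{L^1}\le4$. We integrate $\dv(\gamma(P)X)$, and then use \eqref{R} with $g=u\gamma'(P)$ together with $\widetilde A\na u=X$:
\[
N\int_\Om\gamma(P)-\int_\Ga\gamma(P)\rho\,d\sigma=-\int_\Om\gamma'(P)\ip X{\na P}=\int_\Om u\Big[\gamma'(P)Q+\gamma''(P)\ip{\widetilde A\na P}{\na P}\Big].
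\]
The right-hand side is at most $C\ve$, by \eqref{D} and \eqref{lev}. On $\Ga$ we have $\min\{|P|,1\}\le C|\rho-1|$. Removing the mollification, we conclude that $\int_\Om\min\{|P|,1\}\le C\ve$. This suffices, because $|P|\le C$ where $\rho\le3$.
\end{proof}

\section{Locating the bubbles}\label{S4}

We now show that $Y$ is close to a finite set of values, which will be the centres of the bubbles. For an open set $U$, put $D(U)=\int_{\Om\cap U}Q+\int_{\Ga\cap U}(\rho-1)^2$.

\begin{lem}\label{poinc}
Let $U$ be open and convex with diameter at most $C$. Let $\zeta:\RR^N\to\RR$ be Lipschitz with $|\zeta|+|\na\zeta|\le C$, and suppose that $H_0(x-y)\le19/20$ for all $x\in U$ and $y\in\operatorname{supp}\zeta$. If $c$ is a median or the mean value of $w=\zeta(Y)\chi_\Om$ in $U$, then $\int_U|w-c|^2\le CD(U)$.
\end{lem}

\begin{proof}
It is enough to treat a median. At points of $U\cap\overline\Om$ with $Y\in\operatorname{supp}\zeta$ we have $\rho\le19/20$. Hence $|\na w|\le C\sqrt Q$ in $U\cap\Om$, and the part of $\Ga\cap U$ across which $w$ jumps has area at most $CD(U)$. The function $(w-c)|w-c|$ has median zero, so the Poincar\'e inequality in $BV(U)$ gives
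\[
\int_U|w-c|^2\le C\int_{U\cap\Om}|w-c|\sqrt Q+CD(U).
\]
We conclude by Young's inequality.
\end{proof}

\begin{prop}\label{bub}
There are an integer $0\le m\le C$, points $z_1,\dots,z_m$ within distance $C$ of $\Om$, and functions $w_i\in W^{1,2}(\Om)\cap C(\overline\Om;[0,1])$ with disjoint supports, extended by zero, with the following properties. Here $v=\min\{\kappa,|Y-z_1|,\dots,|Y-z_m|\}$.
\begin{enumerate}[\rm(i)]
\item $\int_\Om v^2+\int_\Ga v^2\le CD$.
\item On $\{w_i>0\}$ we have $\rho<3$ and $|Y-z_i|=v<\kappa$. Also $\int_\Om|\na w_i|+\int_\Om(1-\sum_jw_j)\le CD$.
\item $\int_{B_{4/5}(z_i)}\big(1-w_i+|Y-z_i|^2\big)+\int_{\Ga\cap B_{4/5}(z_i)}\rho\,d\sigma\le CD$.
\item If $|z-z_i|\le\kappa$, then $\|w_i-\chi_{B_1(z)}\|_{L^1(\RR^N)}\le CD+C\int_\Ga w_i\,|H_0(x-z)-1|$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1: the centres.} Tile $\RR^N$ by cubes $U$ of diameter $\kappa$ and centre $x_U$. Call $U$ \emph{heavy} if
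\[
|\{x\in U\cap\Om:|Y-x_U|\le3\kappa\}|\ge|U|/2 .
\]
There are at most $C$ heavy cubes. If $U$ is not heavy, apply Lemma \ref{poinc} with a cut-off equal to $1$ on $\BB_{2\kappa}(x_U)$ and supported in $\BB_{3\kappa}(x_U)$. Zero is a median, so
\begin{equation}\label{light}
|U\cap\Om\cap\{|X|\le\kappa\}|\le CD(U).
\end{equation}

If $U$ is heavy, let $U'=B_{9/10}(x_U)\supset U$. Let $\zeta$ be a cut-off equal to $1$ on $\BB_{3\kappa}(x_U)$ and supported in $\BB_{4\kappa}(x_U)$, and put $w=\zeta(Y)\chi_\Om$. Lemma \ref{poinc} applies on $U'$ to $w$ and to the components of $w(Y-x_U)$. Since $w=1$ on half of $U$, we get $\int_{U'}(1-w)^2\le CD$. Define $z_U$ so that $z_U-x_U$ is the mean value of $w(Y-x_U)$ in $U'$. Then $|z_U-x_U|\le4\kappa$. As $|Y-x_U|\le C$ in $U'$, it follows that
\begin{equation}\label{heavy}
|U'\setminus\Om|+\int_{U'}|Y-z_U|^2\le CD,\qquad B_{17/20}(z_U)\subset U'.
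\end{equation}

Among the points $z_U$ choose a maximal family $z_1,\dots,z_m$ for which the balls $B_{4/5}(z_i)$ are disjoint. Then $|z_i-z_j|\ge80\kappa$ for $i\ne j$. For each heavy $U$ there is an $i$ such that $B_{17/20}(z_U)\cap B_{17/20}(z_i)$ contains a Wulff ball of radius $1/20$. By \eqref{heavy}, $|z_U-z_i|^2\le CD$. Summing \eqref{light} and \eqref{heavy}, we obtain $\int_{\Om\cap\{|X|\le\kappa\}}v^2\le CD$.

Now apply Lemma \ref{hardy} to $g=v^2$. Since $|\na v|\le C\sqrt Q$ where $\rho<3$, we get
\[
\int_\Ga v^2+\int_\Om v^2\le CD+C\int_\Om v\sqrt Q,
\]
and (i) follows.

\textbf{Step 2: the functions $w_i$.} On $\overline\Om$ set
\[
w_i=\min\big\{1,(2-2|Y-z_i|/\kappa)^+\big\}\cdot\min\big\{1,(3-\rho)^+\big\}.
\]
The set $\Sigma=\Om\cap(\{v\ge\kappa/2\}\cup\{\rho>2\})$ has measure at most $CD$. In $\Om\setminus\Sigma$ we have $\sum_jw_j=1$, and $|\na w_i|\le C(1+\sqrt Q)\chi_\Sigma$ almost everywhere in $\Om$. This gives (ii).

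By \eqref{heavy} and Lemma \ref{small}, the volume integral in (iii) is at most $CD$, even over $B_{17/20}(z_i)$. Let $\eta$ be a cut-off between $B_{4/5}(z_i)$ and $B_{17/20}(z_i)$. Then
\[
\int_\Ga\eta(1-w_i)\rho\,d\sigma=\int_\Om\dv\big(\eta(1-w_i)X\big)\le CD .
\]
On $\Ga\cap B_{4/5}(z_i)\cap\{w_i>0\}$ we have $\rho\le81/100$, so this set has area at most $CD$. This proves (iii).

\textbf{Step 3: proof of (iv).} Let $r=H_0(x-z)$ and $Z=(1-\max\{r,\frac12\}^{-N})(x-z)$. Then $|Z|\le C|r-1|$, and $\dv Z=N$ for $r>\frac12$. The fields $Z^+=Z\chi_{\{r>1\}}$ and $Z^-=Z\chi_{\{r<1\}}$ are Lipschitz, and they are bounded by $C$ on the support of $w_i$. By (ii),
\[
\Big|\int w_i\dv Z^\pm\Big|\le CD+C\int_\Ga w_i|r-1| .
\]
For $Z^+$ the integral on the left is $N\int_{\{r>1\}}w_i$. Since $Z^-$ has compact support, (iii) gives
\[
-\int w_i\dv Z^-=\int(1-w_i)\dv Z^-\ge N\int_{\{r<1\}}(1-w_i)-CD .
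\]
Adding the two estimates proves (iv).
\end{proof}

\begin{cor}\label{half}
If $D\le1$, then
\begin{gather}
\int_\Ga\min\Big\{1,\min_i|\nu_H-(x-z_i)|^2\Big\}\le CD,\label{gauss}\\
\sum_i\|w_i-\chi_{B_1(z_i)}\|_{L^1}+\Big\|\chi_\Om-\sum_i\chi_{B_1(z_i)}\Big\|_{L^1}+|\cI(\Om)-m|\le C\sqrt D.\label{sqrt}
\end{gather}
\end{cor}

\begin{proof}
On $\Ga$ we have $\nu_H-(x-z_i)=(1-\rho)\nu_H-(Y-z_i)$, so \eqref{gauss} follows from (i). By \eqref{point}, $w_i|H_0(x-z_i)-1|\le C(|\rho-1|+v)$ on $\Ga$. Hence \eqref{sqrt} follows from (i), (ii), (iv) and \eqref{norm}.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S5}

\begin{proof}[Proof of Theorem \ref{T1}]
Here constants may depend on the quantities listed in the statement. By \eqref{norm}, the diameter bounds $\cI(\Om)$, so the previous sections apply. Let $\beta=\|\cM^H-1\|_{L^2(\Ga)}$. For any $z\in\Om$ the left-hand side of \eqref{eT1} is at most $C$. We may therefore assume that $\beta$ is small, and then so is $D\le C\beta$.

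We claim that $m=1$. By \eqref{sqrt} we have $m\ge1$, and $m=1$ in case (a). In case (b), suppose that $m\ge2$. By Proposition \ref{bub}(ii) and the coarea formula, some set $E=\{w_1>t\}\cap\Om$ with $\frac14<t<\frac34$ has $\Hn(\Om\cap\partial^*E)\le CD$. It is disjoint from $\{w_2>0\}$, so \eqref{sqrt} gives $\min\{|E|,|\Om\setminus E|\}\ge\frac34|B_1|$. For small $D$ this contradicts (b).

Put $z=z_1$. By the diameter bound, $|Y-z|\le C$ on $\Ga$, and hence $|Y-z|\le Cv$ there. Formula \eqref{var} with $Z=x-z$ is Minkowski's identity, and it gives $\int_\Ga(1-\cM^H)\ip{x-z}\nu=0$. As in \cite{GP}, we subtract this from \eqref{D}. Since
\begin{equation}\label{sub}
\rho^2H(\nu)-\ip{x-z}\nu=\rho(\rho-1)H(\nu)-\ip{Y-z}\nu\qquad\text{on }\Ga,
\end{equation}
we obtain
\[
D\le C\int_\Ga|1-\cM^H|\,(|\rho-1|+v)\le C\beta\sqrt D .
\]
Thus $D\le C\beta^2$. As $|\nu_H-(x-z)|\le C$ on $\Ga$, estimate \eqref{eT1} follows from \eqref{gauss} and \eqref{point}.
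\end{proof}

\section{Proof of Theorem \ref{T2}}\label{S6}

In this section constants may depend on $N$, $H$ and $M$. We must improve $\sqrt D$ to $\ve$ in \eqref{sqrt}, which requires adjusting the centres. We start with the equation linearised at a Wulff ball. Let $A_0=(\na^2V_0)^{-1}$. This matrix is $0$-homogeneous and of class $C^{0,\alpha}$ away from the origin.

\begin{lem}\label{lin}
Let $\vp$ be Lipschitz in $B_{3/4}$, let $G=\vp-\ip x{\na\vp}$, and let $\eta\ge0$. Suppose that $\|G\|_{L^1(B_{3/4})}\le\eta$ and
\[
\Big|\int\ip{A_0\na\vp}{\na h}\Big|\le\eta\|h\|_{C^1}\qquad\text{for all }h\in C^1_c(B_{1/4}\setminus\overline B_{1/8}).
\]
Then there is $b\in\RR^N$ with $\|\vp-\ip b{\na V_0}\|_{L^1(B_{3/4})}\le C\eta$.
\end{lem}

\begin{proof}
Write $x=r\theta$ with $r=H_0(x)$ and $\theta\in\cW:=\partial B_1$. Then $dx=r^{N-1}dr\,d\sigma(\theta)$, where $\sigma$ now denotes the anisotropic area of $\cW$. We extend functions on $\cW$ by $0$-homogeneity and set
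\[
\cJ(f,g)=\int_\cW\big(\ip{A_0\na f}{\na g}-(N-1)fg\big)\,d\sigma .
\]
Since $A_0\na H_0=\theta$, we have $\ip{A_0\na H_0}{\na H_0}=1$, and $\ip{A_0\na H_0}{\na g}=0$ for $0$-homogeneous $g$.

\textbf{Step 1: every $f$ in the kernel of $\cJ$ has the form $\ip b{\na H_0}$.} This goes back to Hilbert (see \cite{KoM}). We give a proof valid for our regularity of $H$. By elliptic regularity $f\in C^1$, and polar coordinates show that $\dv(A_0\na(rf))=0$ weakly away from the origin. Change variables by $x=\na V(\xi)$. The $1$-homogeneous function $\psi(\xi)=(rf)(\na V(\xi))$ then solves $\dv(\cof(\na^2V)\na\psi)=0$ for $\xi\neq 0$.

The cofactor matrix is H\"older continuous and divergence free. On small balls, the Schauder solution of $\tr(\cof(\na^2V)\na^2\widetilde\psi)=0$ with boundary values $\psi$ therefore solves the same weak equation. It equals $\psi$ by the maximum principle, so $\psi\in C^2(\RR^N\setminus\{0\})$.

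Consequently $Z=A_0\na(rf)=\na\psi\circ\na V_0$ is $C^1$ and divergence free away from the origin, with $\na Z=\na^2\psi\,\na^2V_0$. Homogeneity of $\psi$ gives $(\na H_0)^T\na Z=0$. Testing $\dv\partial_jZ=0$ with $\chi(r)Z_j$, where $\chi\in C_c^\infty(0,\infty)$, we get $\int\chi(r)\tr((\na Z)^2)=0$. The trace is nonnegative and vanishes only where $\na^2\psi=0$. Hence $\psi(\xi)=\ip b\xi$, which is the claim.

\textbf{Step 2: reduction to $\cW$.} Fix $0\le\chi\in C_c^\infty(\frac18,\frac14)$ with $\int\chi r^{N-2}dr=1$, and now let $f(\theta)=\int\chi r^{N-3}\vp(r\theta)\,dr$. This is an average of $\vp(r\theta)/r$, and $\partial_r(\vp/r)=-G/r^2$. Thus
\[
|\vp(s\theta)-sf(\theta)|\le s\int_{\min\{s,1/8\}}^{3/4}|G(r\theta)|\,r^{-2}dr ,
\]
and Fubini's theorem gives $\|\vp-rf\|_{L^1(B_{3/4})}\le C\eta$. Using $r\partial_r\vp=\vp-G$ twice, we also find
\[
\int r^{N-1}\chi'\,\partial_r\vp\,dr=-(N-1)f+\int\big(r^{N-3}\chi-r^{N-2}\chi'\big)G\,dr .
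\]
The hypothesis with $h=\chi(r)g(\theta)$ therefore yields $|\cJ(f,g)|\le C\eta\|g\|_{C^1(\cW)}$ for all $g\in C^1(\cW)$.

\textbf{Step 3: duality.} Let $\Pi$ be the $L^2(\sigma)$ projection onto the kernel of $\cJ$, and let $f_0=f-\Pi f$. By the Fredholm alternative there is $g$, orthogonal to the kernel, with $\cJ(\phi,g)=\int_\cW(\sgn f_0-\Pi\sgn f_0)\phi\,d\sigma$ for all $\phi\in W^{1,2}(\cW)$. The datum is bounded and the coefficients are H\"older continuous, so $\|g\|_{C^1}\le C$ by \cite[Theorems 8.17 and 8.32]{GT}. Hence $\int_\cW|f_0|\,d\sigma=\cJ(f,g)\le C\eta$. By Step 1, $r\,\Pi f=\ip b{\na V_0}$ for some $b$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
With $m=1$ the left-hand side of \eqref{eT2} is at most $C$, so we may assume that $\ve$ is small. The argument works with any small positive upper bound for $\ve$, so by a limiting argument we may also assume $\ve>0$. Take $z_i$ and $w_i$ from Proposition \ref{bub}. By \eqref{sqrt}, $m\ge1$. Fix $i$.

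\textbf{Step 1: comparison with a Wulff ball.} Let $|z-z_i|\le L\sqrt\ve\le\kappa$. In Steps 1--3 the constants may also depend on $L$. Set
\[
\vp=\vp_z=V_0(x-z)-\tfrac12-u,\qquad F=Y-z,\qquad t=t(z)=\|\vp_z\|_{L^1(B_{1/2}(z))}.
\]
In $\Om\cap\{\rho\le3\}$ we have $\na\vp=\na V_0(x-z)-\na V_0(x-z-F)$, $X=\na V(\na u)$ and $\vp-P=V(\na u+\na\vp)-V(\na u)$. Hence
\begin{equation}\label{tay}
|\na\vp|\le C|F|,\qquad|\vp-P-\ip X{\na\vp}|\le C|F|^2\qquad\text{in }\Om\cap\{\rho\le3\}.
\end{equation}

Translate so that $z=0$, and note that $B_{3/4}\subset B_{4/5}(z_i)$. In $B_{3/4}$ we have $|\vp|+|F|\le C$. Let $E=(1+\tau)\chi_{\{\rho>3\}}+\chi_{\RR^N\setminus\Om}$. By Lemma \ref{small} and Proposition \ref{bub}(iii),
\begin{equation}\label{err}
\int_{B_{3/4}}(|F|^2+E)\le C\ve,\qquad|\na\vp|\le C(|F|+E)\quad\text{in }B_{3/4}.
\end{equation}
Together with \eqref{tay} and Proposition \ref{linP}, this gives
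\begin{equation}\label{hom}
\|\vp-\ip x{\na\vp}\|_{L^1(B_{3/4})}\le C\ve,\qquad t\le C\sqrt\ve .
\end{equation}

In the sense of distributions, $\dv F=\mu:=N\chi_{\RR^N\setminus\Om}\,dx+\rho\,\sigma|_\Ga$. By Proposition \ref{bub}(iii), $\mu(B_{3/4})\le C\ve$. Finally, $F=\na\Phi(\na u+\na\vp)-\na\Phi(\na u)$ in $B_{3/4}$. Since $0\le\na^2\Phi\le\Lambda I$, we have $\ip F{\na\vp}\ge|F|^2/\Lambda$ there.

\textbf{Step 2: an estimate below the energy exponent.} Fix $q\in(1,1+\alpha]$ so close to $1$ that $p:=q^2/(2-q)<N/(N-1)$. We claim that
\begin{equation}\label{Lq}
\|F\|_{L^q(B_{1/4})}\le C(t+\ve).
\end{equation}
We follow the method of Boccardo and Gallou\"et \cite{BG}. Put $\Psi(s)=\ve+\|\vp\|_{L^p(B_s)}$. Given $\frac14\le r<s\le\frac12$, let
\[
T=\Psi(s),\qquad\omega=1+|\vp|/T,\qquad\Theta(y)=\int_0^{y/T}(1+|y'|)^{-q}\,dy' .
\]
Then $|\Theta|\le C$, $\Theta'(\vp)=T^{-1}\omega^{-q}$ and $\int_{B_s}\omega^q\le\int_{B_s}\omega^p\le C$. Let $\eta$ be a cut-off between $B_r$ and $B_s$. Testing $\dv F=\mu$ with $\eta^2\Theta(\vp)$ and using Young's inequality, we get
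\[
\frac1T\int\eta^2\omega^{-q}|F|^2\le C\ve+CT\int|\na\eta|^2\omega^q\le\frac{CT}{(s-r)^2}.
\]
By H\"older's inequality,
\begin{equation}\label{cac}
\|F\|_{L^q(B_r)}\le\Big(\int_{B_r}\omega^{-q}|F|^2\Big)^{\frac12}\Big(\int_{B_r}\omega^p\Big)^{\frac{2-q}{2q}}\le\frac{C\Psi(s)}{s-r}.
\end{equation}
By \eqref{err} and the Sobolev inequality, $\|\vp\|_{L^{N/(N-1)}(B_r)}$ obeys the same bound. Interpolating between $L^1$ and $L^{N/(N-1)}$, we find $k=k(N,p)>0$ such that
\[
\Psi(r)\le\tfrac12\Psi(s)+\ve+C(s-r)^{-k}\,t .
\]
The usual iteration over radii \cite[Lemma 6.1]{Gi} gives $\Psi(3/8)\le C(t+\ve)$. Now \eqref{Lq} follows from \eqref{cac}.

\textbf{Step 3: moving the centre.} Since $\na V_0$ is globally Lipschitz and $C^{1,\alpha}$ away from the origin,
\[
|A_0\na\vp-F|\le C(|F|^q+E)\qquad\text{in }B_{1/4}\setminus B_{1/8}.
\]
By \eqref{err}, \eqref{hom}, \eqref{Lq} and the bound on $\mu$, Lemma \ref{lin} applies with $\eta=C(\ve+t^q)$. The resulting vector satisfies $|b|\le C\|\ip b{\na V_0}\|_{L^1(B_{1/2})}\le C(t+\ve)$. Moreover $|\vp_{z+b}-\vp_z+\ip b{\na V_0(x-z)}|\le C|b|^2$, and $B_{1/2}(z+b)\subset B_{3/4}(z)$ for small $\ve$. Therefore
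\[
t(z+b)\le C\big(\ve+t(z)^q\big),\qquad|b|\le C\sqrt\ve .
\]
Start from $z=z_i$, where $t\le C\sqrt\ve$, and apply this $n$ times, with $n$ fixed so that $q^n\ge2$. The number of steps is fixed, so $L$ and all constants remain bounded in terms of $N,H,M$. We arrive at a point $z_i'$ with
\begin{equation}\label{new}
|z_i'-z_i|\le C\sqrt\ve\le\kappa,\qquad t(z_i')\le C\ve .
\end{equation}

\textbf{Step 4: from the centre to the boundary.} Take $z=z_i'$ and apply Lemma \ref{hardy} to $g=w_i|\vp|\le C$. If $w_i>0$ and $|X|\le\kappa$, then $|x-z|\le3\kappa$. So the integral of $g$ over $\{|X|\le\kappa\}$ is at most $t(z)\le C\ve$. By \eqref{tay}, in $\Om\cap\{\rho<3\}$,
\[
\big(\ip X{\na g}-g\big)^++g^2\le Cw_i\big(|P|+|F|^2\big)+C|\na w_i| .
\]
Also $g\sqrt Q\le g^2+Q$ and $w_i|F|^2\le2v^2+C\ve$. Propositions \ref{linP} and \ref{bub} now give $\int_\Ga g\le C\ve$.

On $\Ga$ we have $2|\vp|=|H_0(x-z)^2-1|\ge|H_0(x-z)-1|$. Proposition \ref{bub}(iv) thus yields $\|w_i-\chi_{B_1(z_i')}\|_{L^1}\le C\ve$. Summing over $i$ and using Proposition \ref{bub}(ii), we bound the first term of \eqref{eT2}, with centres $z_i'$. By \eqref{norm}, the second term is at most $N$ times the first. The third is bounded by \eqref{gauss} and \eqref{new}.
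\end{proof}

\section{Proof of Theorem \ref{T3}}\label{S7}

Here $M=2$, and constants depend on $N,\lambda,\Lambda,\vartheta,C_S$. Let $\beta=\|\cM^H-c\|_{L^2(\Ga)}$.

\begin{proof}[Proof of Theorem \ref{T3}]
\textbf{Step 1: a bound on $c$.} Since $|\Om|\ge|B_1|$ and $\Hn(\Ga)\le C$, the relative isoperimetric inequality on a unit grid gives a cube, with centre $x_0$, containing at least volume $1/C$ of $\Om$. The field $Z=(x-x_0)(1+|x-x_0|^2)^{-1/2}$ has positive divergence, so $\int_\Ga\ip Z\nu\ge1/C$. By \eqref{var}, $|c|\le C(1+\beta)$. The other terms on the left of \eqref{eT3} are bounded, so we may assume that $\beta$ is small.

\textbf{Step 2: most of $\Ga$ lies in a few cubes.} Let $\Ga_0$ be the set of $x\in\Ga$ such that
\[
\int_{\Ga\cap\BB_r(x)}|\cM^H-c|^2\le\omega_x(r):=\Hn(\Ga\cap\BB_r(x))\qquad\text{for all }r\in(0,1].
\]
By the Besicovitch covering theorem, $\Hn(\Ga\setminus\Ga_0)\le C\beta^2$. For $x\in\Ga_0$, inequality \eqref{MS} with radial cut-offs gives $\omega_x\le C\omega_x^{1/(N-1)}(\omega_x'+\omega_x)$ almost everywhere in $(0,1)$. Since $\omega_x$ is positive and nondecreasing, integration yields
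\begin{equation}\label{dens}
\Hn(\Ga\cap\BB_1(x))\ge1/C\qquad\text{for }x\in\Ga_0 .
\end{equation}
Tile $\RR^N$ by closed cubes of volume $2|\Om|$, and let $S$ be the union of those meeting $\Ga_0$. By \eqref{dens}, $S$ consists of at most $C$ cubes. The relative isoperimetric inequality in the other cubes gives $|\Om\setminus S|+\Hn(\Ga\setminus S)\le C\beta^2$. Hence, if $\|Z\|_{C^1}\le C$ and $\na Z=I$ on $S$, then \eqref{var} and \eqref{norm} give
\begin{equation}\label{mink}
\Big|\int_\Ga\cM^H\ip Z\nu-P_H(\Om)\Big|+\Big|\int_\Ga\ip Z\nu-P_H(\Om)\Big|\le C\beta^2 .
\end{equation}

Such a field exists. Indeed, by repeatedly merging nearby balls, we can cover $S$ by balls $\BB_L(x_j)$ with $1\le L\le C$ whose doubles are disjoint. We then take $Z=x-x_j$ on $\BB_L(x_j)$ and cut off. For this field, \eqref{mink} gives $|c-1|\le C\beta$. Consequently $\|\cM^H-1\|_{L^2(\Ga)}\le C\beta$ and $D\le C\beta$.

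\textbf{Step 3: conclusion.} By \eqref{sqrt}, $m=1$. Put $z=z_1$. For small $D$, \eqref{gauss} and \eqref{dens} force $\Ga_0$ to lie within distance $C$ of $z$. So there is $L\le C$ such that $\BB_L(z)$ contains both $S$ and $\Ga\cap\{v<\kappa\}$. Choose $Z$ with $\|Z\|_{C^1}\le C$ and $Z=x-z$ on $\BB_L(z)$. Then
\[
|\rho^2H(\nu)-\ip Z\nu|\le C(|\rho-1|+v)\qquad\text{on }\Ga,
\]
by \eqref{sub} where $v<\kappa$, and trivially elsewhere. From \eqref{D} and \eqref{mink} we get $D\le C\beta\sqrt D+C\beta^2$, that is, $D\le C\beta^2$. By \eqref{sqrt}, \eqref{gauss}, \eqref{point} and $|\nu-\nu_z|\le2$,
\[
|\Om\triangle B_1(z)|^2+\|\nu-\nu_z\|_{L^2(\Ga)}^2\le C\beta^2 .
\]

It remains to bound $\cI=\cI(\Om)$, which we do as in \cite{FJ,Ne}. The field $(x-z)/H_0(x-z)=\na H(\nu_z)$ has divergence $(N-1)/H_0(x-z)$. Among sets of given volume, the integral of this function is largest on a Wulff ball centred at $z$. Hence
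\[
|B_1|(\cI-1)\le N|B_1|\big(\cI-\cI^{1-\frac1N}\big)\le\int_\Ga\big(H(\nu)-\ip{\na H(\nu_z)}\nu\big)\le C\int_\Ga|\nu-\nu_z|^2\le C\beta^2 .\qedhere
\]
\end{proof}

\begin{thebibliography}{DMMN}
\small
\bibitem[BZ]{BZ} Y. Bi, J. Zhou, \emph{Linear quantitative rigidity for almost-CMC surfaces}, arXiv:2601.09457.
\bibitem[BG]{BG} L. Boccardo, T. Gallou\"et, \emph{Non-linear elliptic and parabolic equations involving measure data}, J. Funct. Anal. 87 (1989).
\bibitem[CiM]{CiM} A. Cianchi, V. Maz'ya, \emph{Second-order two-sided estimates in nonlinear elliptic problems}, Arch. Ration. Mech. Anal. 229 (2018).
\bibitem[CM]{CM} G. Ciraolo, F. Maggi, \emph{On the shape of compact hypersurfaces with almost-constant mean curvature}, Comm. Pure Appl. Math. 70 (2017).
\bibitem[CV]{CV} G. Ciraolo, L. Vezzoni, \emph{A sharp quantitative version of Alexandrov's theorem via the method of moving planes}, J. Eur. Math. Soc. 20 (2018).
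\bibitem[DMMN]{DMMN} M. G. Delgadino, F. Maggi, C. Mihaila, R. Neumayer, \emph{Bubbling with $L^2$-almost constant mean curvature and an Alexandrov-type theorem for crystals}, Arch. Ration. Mech. Anal. 230 (2018).
\bibitem[DGPR]{DGPR} G. De Philippis, L. Gennaioli, A. Pigati, F. Rindler, \emph{Scale-invariant bounds on thin sets for measures satisfying a first-order PDE and the anisotropic Michael--Simon inequality}, arXiv:2609.34573.
\bibitem[FZ]{FZ} A. Figalli, Y. R.-Y. Zhang, \emph{Sharp stability of Alexandrov's theorem for $C^1$ domains in the small-excess regime}, arXiv:2606.13335.
\bibitem[FT]{FT} B. Firester, R. Tsiamis, \emph{The anisotropic Michael--Simon inequality}, arXiv:2608.31164.
\bibitem[FJ]{FJ} N. Fusco, V. Julin, \emph{A strong form of the quantitative isoperimetric inequality}, Calc. Var. Partial Differential Equations 50 (2014).
\bibitem[GT]{GT} D. Gilbarg, N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.
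\bibitem[Gi]{Gi} E. Giusti, \emph{Direct Methods in the Calculus of Variations}, World Scientific, 2003.
\bibitem[GP]{GP} J. Gon\c{c}alves da Silva, G. Poggesi, \emph{Optimal quantitative stability for the anisotropic Alexandrov soap bubble theorem and Heintze--Karcher inequality}, arXiv:2610.39365.
\bibitem[HLMG]{HLMG} Y. He, H. Li, H. Ma, J. Ge, \emph{Compact embedded hypersurfaces with constant higher order anisotropic mean curvatures}, Indiana Univ. Math. J. 58 (2009).
\bibitem[JMOS]{JMOS} V. Julin, M. Morini, F. Oronzio, E. Spadaro, \emph{A sharp quantitative Alexandrov inequality and applications to volume preserving geometric flows in 3D}, Arch. Ration. Mech. Anal. (2025).
\bibitem[JN]{JN} V. Julin, J. Niinikoski, \emph{Quantitative Alexandrov theorem and asymptotic behavior of the volume preserving mean curvature flow}, Anal. PDE 16 (2023).
\bibitem[KK]{KK} E. Kim, D. Kwon, \emph{Area-preserving anisotropic mean curvature flow in two dimensions}, arXiv:2405.08296.
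\bibitem[KoM]{KoM} A. V. Kolesnikov, E. Milman, \emph{Local $L^p$-Brunn--Minkowski inequalities for $p<1$}, Mem. Amer. Math. Soc. 277 (2022).
\bibitem[KM]{KM} B. Krummel, F. Maggi, \emph{Isoperimetry with upper mean curvature bounds and sharp stability estimates}, Calc. Var. Partial Differential Equations 56 (2017).
\bibitem[Li]{Li} G. M. Lieberman, \emph{Boundary regularity for solutions of degenerate elliptic equations}, Nonlinear Anal. 12 (1988).
\bibitem[MP]{MP} R. Magnanini, G. Poggesi, \emph{On the stability for Alexandrov's Soap Bubble theorem}, J. Anal. Math. 139 (2019).
\bibitem[MS]{MS} J. H. Michael, L. M. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\RR^n$}, Comm. Pure Appl. Math. 26 (1973).
\bibitem[Ne]{Ne} R. Neumayer, \emph{A strong form of the quantitative Wulff inequality}, SIAM J. Math. Anal. 48 (2016).
\bibitem[Po]{Po} G. Poggesi, \emph{Bubbling and quantitative stability for Alexandrov's Soap Bubble Theorem with $L^1$-type deviations}, J. Math. Pures Appl. 204 (2025), 103784.
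\bibitem[Re]{Re} R. C. Reilly, \emph{Applications of the Hessian operator in a Riemannian manifold}, Indiana Univ. Math. J. 26 (1977).
\bibitem[Sa]{Sa} M. Santilli, \emph{Bubbling of almost critical points of anisotropic isoperimetric problems with degenerating ellipticity}, arXiv:2603.25644.
\bibitem[We]{We} H. F. Weinberger, \emph{Remark on the preceding paper of Serrin}, Arch. Ration. Mech. Anal. 43 (1971).
\end{thebibliography}

\end{document}
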